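# Synchronization and mixing for energy-critical stochastic wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unique ergodicity and stretched-exponential mixing for the white-forced damped wave equation at the energy-critical exponent, for arbitrarily weak damping. This covers the quintic equation on $\mathbb T^3$ with nondegenerate noise, and the cubic equation on $\mathbb T^4$ with finite-rank noise. In three dimensions finite-rank noise suffices for every power $3\le p<5$, also on bounded domains. The proof synchronizes two solutions through a finite-rank coupling. A new interaction Morawetz estimate on null hyperplanes is used in dimension four. It also gives $\|u\|_{L^5(\mathbb R^{1+4})}\le CE^{1/2}$ for the deterministic energy-critical equation.

## 1. Introduction

Let $\mathcal O$ be the torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with $d\in\{3,4\}$, or a smooth bounded domain in $\mathbb R^3$ with Dirichlet conditions. Let $A=m-\Delta$, with $m>0$ on a torus and $m\ge0$ on a domain. Let $(e_j)$ be an orthonormal eigenbasis, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Write $\|u\|_{H^s}=\|A^{s/2}u\|_2$, $\mathcal H=H^1\times L^2$ and $u[t]=(u(t),u_t(t))$.

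For $\gamma>0$ and independent Brownian motions $\beta_j$, consider

$$u_{tt}+2\gamma u_t+Au+|u|^{p-1}u=\partial_tW,\qquad W(t)=th+\sum_j b_j\beta_j(t)e_j. \tag{1}$$

We assume that $\|h\|_{H^5}^2+\sum\lambda_j^5b_j^2\le B<\infty$, and that $(h,e_j)=0$ whenever $b_j=0$. Let $P_t$ be the Markov semigroup, and put

$$f(u)=|u|^{p-1}u,\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad \mathcal E(u_0,u_1)=\tfrac12\|(u_0,u_1)\|_{\mathcal H}^2+\int F(u_0).$$

The energy-critical exponent is $p=(d+2)/(d-2)$.

### Previous results

Barbu and Da Prato [2] proved uniqueness of the stationary measure for small subcubic nonlinearities. Martirosyan [15] proved exponential mixing on three-dimensional domains for $p<3$. Liu and Lu [12] recently reached $p=3$ on $\mathbb T^3$, with exponential mixing under a saturating finite-rank white noise. The cubic equation with bounded noise is treated in [13]. For energy-critical stochastic wave equations, global well-posedness is known [4].

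To our knowledge, unique ergodicity was open for every $p>3$ in dimension three, and for $p=3$ in dimension four.

### New results

We use two conditions on the noise:

* **(F$_N$)** $b_j\ne0$ for $j\le N$. All other $b_j$ may vanish.
* **(ND)** $|b_j|\ge c\exp(-\log^\ell(2+j))$ for all $j$, for some $c>0$ and $\ell\ge1$. Any polynomial lower bound suffices.

**Theorem 1.** *Assume one of the following, where $N$ is sufficiently large depending only on $\mathcal O,\gamma,m,p,B$.*

* *(a) $\mathcal O=\mathbb T^3$, $p=5$, and (ND) holds.*
* *(b) $\mathcal O=\mathbb T^4$, $p=3$, and (F$_N$) holds.*
* *(c) $\mathcal O$ is $\mathbb T^3$ or a bounded domain, $3\le p<5$, and (F$_N$) holds.*

*Then (1) has a unique stationary probability measure $\mu$ on $\mathcal H$. There are $C,c>0$ and $\kappa\in(0,1]$ such that*

$$\Big|P_t\varphi(\mathbf y)-\int\varphi\,d\mu\Big|\le C(1+\mathcal E(\mathbf y))\,e^{-ct^\kappa} \tag{2}$$

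*for all $\mathbf y\in\mathcal H$, $t\ge0$ and 1-Lipschitz $\varphi:\mathcal H\to[-1,1]$. In case (c), if (ND) holds, one can take $\kappa=1$.*

Case (b) needs a spacetime bound that is polynomial in the energy. For the deterministic critical equation, bounds depending on the energy were proved in [1, 16]. Tao [19] obtained $C(1+E)^{CE^{105/2}}$ in dimension three and tentatively conjectured a polynomial bound. Better estimates are known under symmetry; see [19] and, in dimension four, [5]. The interaction Morawetz argument of Dodson [9] gives exponential bounds under additional a priori assumptions. We prove the four-dimensional analogue of Tao's conjecture, without symmetry.

**Theorem 2.** *Let $u$ be the global Strichartz solution of $u_{tt}-\Delta u+u^3=0$ on $\mathbb R^{1+4}$ with data in $\dot H^1\times L^2$ and energy $E$. Then*

$$\|u\|_{L^5_{t,x}}\le CE^{1/2},\qquad \|u\|_{L^3_tL^6_x}\le C(1+E)^{7/6}.$$

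We do not treat the three-dimensional quintic equation with finite-rank noise, and we do not prove Tao's conjecture in dimension three. For $p=3$ on $\mathbb T^3$, the result of [12] needs fewer forced modes and gives a better rate than (c) with finite-rank noise.

### Method

Chueshov [7] showed that two identical damped second-order systems synchronize exponentially under a finite-rank coupling. The required rank is determined by an a priori bound that does not depend on the coupling. We use this idea with the coupling hidden in the noise by Girsanov's theorem, as in the asymptotic coupling method (see [6]). Our coupling term has the Foias–Prodi form used in [15].

The argument of [7] uses an absorbing ball and a finite dissipation integral, and white noise destroys both. Proposition 4 replaces them. It measures the concentration of one reference solution in terms of the recent noise, and this determines the rank.

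## 2. Preliminaries

Until Section 6, constants depend only on $\mathcal O,\gamma,m,p,B$, unless stated otherwise. Put $\Box=\partial_t^2-\Delta$ and $L=\partial_t^2+2\gamma\partial_t+A$. Define

$$S=L^p_tL^{2p}_x,\qquad \|w\|_{X(I)}=\sup_{t\in I}\|w[t]\|_{\mathcal H}+\|w\|_{S(I)}.$$

In the critical cases (a) and (b), let $S'=L_t^{p-1}L_x^{2(p+1)}$. Hölder's inequality gives

$$\|f(w)\|_{L^1L^2}=\|w\|_S^p\le\|w\|_{L^\infty L^{p+1}}\|w\|_{S'}^{p-1}. \tag{3}$$

**Strichartz estimates** [10, 3]. On intervals $I=[t_0,t_1]$ of bounded length,

$$\|w\|_{X(I)}\le C\big(\|w[t_0]\|_{\mathcal H}+\|Lw\|_{L^1(I;L^2)}\big).$$

The right side also controls $L^5L^{10}$ when $d=3$, and $S'$ in cases (a) and (b). The same holds with $L$ replaced by $\Box$ or by $(\partial_t+\gamma)^2-\Delta$. For $\Box$ on $\mathbb R^4$ the estimates are global in time, with homogeneous norms. On tori they localize to backward cones by finite speed of propagation.

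**Well-posedness.** We use the standard pathwise theory. For each $W\in C(\mathbb R_+;H^5)$ and each datum in $\mathcal H$, equation (1) has a unique global solution with $u[\cdot]\in C(\mathbb R_+;\mathcal H)$ and locally finite $S$ norm. It depends continuously on the datum and the path.

We recall why. Subtracting a time primitive $Z$ of $W$ gives $\Box v+f(v)=g(v)$, where

$$\|g(v)\|_{L^1(I;L^2)}\le C_W|I|^{1/p}(1+\|v\|_{X(I)})^{p-1}.$$

So the local existence time depends only on the energy and the size of $W$. For $p<5$, $d=3$, this follows by contraction. In the critical cases it follows from the deterministic spacetime bounds [1, 16] and the stability lemma, as in [4]. The energy bound (4) below makes the solution global.

In cases (a) and (b), regularity $H^5\times H^4$ persists. For zero data, $v=u-Z$ is therefore $C^2$ in $(t,x)$.

**Energy.** For a block length $T\geq1$, put

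$$I_n=[nT,(n+1)T],\qquad \zeta_n=(W-W(nT))|_{I_n},\qquad \xi_n=\sup_{I_n}\|\zeta_n\|_{H^5}.$$

The $\xi_n$ are i.i.d. and satisfy $\mathbb P(\xi_n>x)\le Ce^{-cx^2}$. Also $\mathbb P(\xi_n<x)>0$ for every $x>0$, because $t\mapsto-th$ lies in the support of the Gaussian part of $W$.

On $I_n$ let $u_1=u_t-\zeta_n$ and $\widetilde{\mathcal E}=\mathcal E(u,u_1)+\eta(u,u_1)$, with $\eta>0$ small. Then

$$\begin{aligned}\widetilde{\mathcal E}'={}&-(2\gamma-\eta)\|u_1\|_2^2-\eta\|u\|_{H^1}^2-\eta\|u\|_{p+1}^{p+1}-2\gamma\eta(u,u_1)\\&+\big(\zeta_n,\,Au+f(u)+(\eta-2\gamma)u_1-2\gamma\eta u\big)\\ \le{}&-c\widetilde{\mathcal E}+C(\xi_n^2+\xi_n^{p+1}),\end{aligned}$$

with $c,C$ independent of $T$. Fix $T$ so large that

$$\begin{aligned}\mathcal E(u[(n+1)T])&\le\tfrac12\mathcal E(u[nT])+C(\xi_n^2+\xi_n^{p+1}),\\ \sup_{I_n}\mathcal E(u[t])&\le C\big(\mathcal E(u[nT])+\xi_n^2+\xi_n^{p+1}\big),\end{aligned} \tag{4}$$

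and so that the time-$T$ map of $Lw=0$ has norm at most $e^{-4}$ on $\mathcal H$.

## 3. An interaction estimate on null hyperplanes

After integration along a null direction, the conservation laws of the wave equation take the Schrödinger form. This is the familiar Galilean structure of light-front coordinates. In dimension four there are three transverse variables, so the interaction functional of Colliander, Keel, Staffilani, Takaoka and Tao [8] applies.

**Lemma 3.** *Let $\chi\in C_c^\infty(\mathbb R^{1+4})$, and let $v$ be a $C^2$ solution of $\Box v+v^3=g$ near its support. Put $\phi=\chi v$, $g_\chi=\chi g+[\Box,\chi]v$, and*

$$\mathcal R=\|g_\chi\|_{L^1L^2}\|\nabla_{t,x}\phi\|_{L^\infty L^2}+\|\chi(\nabla_{t,x}\chi)v^4\|_{L^1_{t,x}}.$$

*Then $\|\phi\|_{L^5_{t,x}}\le C\mathcal R^{1/2}$, with an absolute constant $C$.*

**Proof.** Let $G=\chi^2v^4/4\ge0$. From $\Box\phi+v^2\phi=g_\chi$ we get, for every unit directional derivative $\partial_\mu$,

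$$\Box\phi\,\partial_\mu\phi+\partial_\mu G=R_\mu,\qquad \phi\Box\phi+4G=\phi g_\chi. \tag{5}$$

Here $R_\mu=g_\chi\partial_\mu\phi-\frac12\chi(\partial_\mu\chi)v^4$, so $\|R_\mu\|_{L^1}\le\mathcal R$.

Write $x=(y,x_4)$ with $y\in\mathbb R^3$, and set $\tau=(t+x_4)/\sqrt2$ and $\sigma=(t-x_4)/\sqrt2$. Then $\Box=2\partial_\tau\partial_\sigma-\Delta_y$. Write $\langle\cdot\rangle=\int\cdot\,d\sigma$ and define functions of $(\tau,y)$ by

$$\rho=\langle\phi_\sigma^2\rangle,\quad J_i=-\langle\phi_\sigma\phi_i\rangle,\quad \Pi_{ik}=\langle\phi_i\phi_k\rangle,\quad \mathcal L=\langle\phi_\sigma\phi_\tau-\tfrac12|\nabla_y\phi|^2-G\rangle.$$

Indices $i,k$ refer to $y$, and repeated indices are summed. Integrating (5) in $\sigma$ gives

$$\begin{aligned}\partial_\tau\rho+\partial_iJ_i&=\langle R_\sigma\rangle,\\ \partial_\tau J_i+\partial_k\Pi_{ik}+\partial_i\mathcal L&=-\langle R_i\rangle,\\ \mathcal L&=\langle G\rangle-\tfrac14\Delta_y\langle\phi^2\rangle-\tfrac12\langle\phi g_\chi\rangle.\end{aligned} \tag{6}$$

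Taking $\mu=\tau$ in (5) also gives

$$\partial_\tau\int\langle\tfrac12|\nabla_y\phi|^2+G\rangle\,dy=\int\langle R_\tau\rangle\,dy.$$

Since $\phi$ has compact support, $\|\rho(\tau)\|_1\le\mathcal R$ for all $\tau$. By Cauchy–Schwarz, $\|J(\tau)\|_1\le\sqrt2\,\mathcal R$.

Let $a(y)=|y|$. Below, derivatives of $a$ are evaluated at $y-y'$, and a prime denotes evaluation at $y'$. Define

$$\mathcal M(\tau)=\iint\rho'J_i\,a_i\,dy\,dy'.$$

As $a\in W^{2,1}_{\rm loc}(\mathbb R^3)$, we may integrate by parts in (6) to get

$$\frac{d\mathcal M}{d\tau}=\iint a_{ik}(\rho'\Pi_{ik}-J_iJ_k')+\iint\frac{2\rho'\mathcal L}{|y-y'|}+\iint a_i\big(\langle R_\sigma\rangle'J_i-\rho'\langle R_i\rangle\big).$$

After symmetrization in $y,y'$, the first term equals

$$\tfrac12\int a_{ik}\Theta_i\Theta_k\,d\sigma\,d\sigma'\,dy\,dy',\qquad \Theta=\phi_\sigma(\sigma',y')\nabla_y\phi(\sigma,y)-\phi_\sigma(\sigma,y)\nabla_y\phi(\sigma',y').$$

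It is nonnegative because $a$ is convex. The third term has $L^1_\tau$ norm at most $C\mathcal R^2$. By the last line of (6) and $-\Delta|y|^{-1}=4\pi\delta_0$, the second term is at least

$$2\pi\int\rho\,\langle\phi^2\rangle\,dy-\iint\frac{\rho'\langle|\phi g_\chi|\rangle}{|y-y'|}\,dy\,dy'.$$

Hardy's inequality in $\mathbb R^3$ bounds the $\tau$-integral of the last term by

$$2\mathcal R\iint\|\nabla_y\phi\|_{L^2_y}\|g_\chi\|_{L^2_y}\,dx_4\,dt\le2\mathcal R^2.$$

Since $\mathcal M$ has compact support, we conclude that $\iint\rho\langle\phi^2\rangle\,dy\,d\tau\le C\mathcal R^2$. Moreover, $\sup_\sigma\phi^2\le\langle|\phi\phi_\sigma|\rangle\le(\rho\langle\phi^2\rangle)^{1/2}$. Hence

$$\iint\sup_\sigma|\phi|^4\,dy\,d\tau\le C\mathcal R^2. \tag{7}$$

By rotation, (7) holds for every null direction. Choose five linearly independent null directions as coordinate axes of $\mathbb R^5$. Let $\phi_i^*$ be the supremum of $|\phi|$ along the $i$-th axis; it is a function of the other four coordinates. The Loomis–Whitney inequality [14] and (7) give

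$$\int_{\mathbb R^5}|\phi|^5\le\int_{\mathbb R^5}\prod_{i=1}^5\phi_i^*\le C\prod_{i=1}^5\|\phi^*_i\|_{L^4(\mathbb R^4)}\le C\mathcal R^{5/2}.\qquad\blacksquare$$

**Proof of Theorem 2.** By approximation we may assume that the data lie in $C_c^\infty$. Then $u$ is smooth and compactly supported at each time [17]. Apply Lemma 3 with $\chi=\chi_0(t/T_1)$ near the support of $u$, where $\chi_0\in C_c^\infty$ equals one on $[-1,1]$. Since $\|u(t)\|_2\le\|u(0)\|_2+C|t|E^{1/2}$, we have $\limsup_{T_1\to\infty}\mathcal R\le CE$. This proves the first bound.

For the second, put $E_1=1+E$. Hölder's inequality gives $\|u\|_{L^3L^6}^3\le\|u\|_{L^5}^{5/3}\|u\|_{L^2L^8}^{4/3}$. So on any time interval,

$$\|u\|_{L^2L^8}\le CE_1^{1/2}+C\|u\|_{L^5}^{5/3}\|u\|_{L^2L^8}^{4/3}. \tag{8}$$

Split $\mathbb R$ into $O(E_1^3)$ intervals on which $\|u\|_{L^5}^5\le cE_1^{-1/2}$. On each, a continuity argument gives $\|u\|_{L^2L^8}\le2CE_1^{1/2}$, and hence $\|u\|_{L^3L^6}^3\le CE_1^{1/2}$. Summing proves the second bound. $\blacksquare$

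## 4. The reference solution does not concentrate

From now on, $u$ is the solution of (1) with $u[0]=0$. Extend $u$ and $W$ by zero to negative times. Put

$$\Lambda_n=2+\max_{0\le k\le n}\frac{\xi_k}{(1+n-k)^2}.$$

**Proposition 4.** *For each $\varepsilon>0$ there is $q=q(\varepsilon)\ge1$ such that the following hold for all $n$ and all noise paths.*

1. *$\|u\mathbf 1_{|u|>M_n}\|_{S(I_n)}\le\varepsilon$, where $M_n=\exp(\Lambda_n^q)$ in cases (a) and (b), and $M_n=\Lambda_n^q$ in case (c).*
2. *In cases (b) and (c), $\|u\|_{S(I_n)}\le\Lambda_n^q$.*

**Proof.** Fix $n$ and write $\Lambda=\Lambda_n$. As $\Lambda\ge2$, multiplicative constants can be absorbed into $\Lambda^C$. We may hold $W$ constant after time $(n+1)T$, since this does not change $u$ on $I_n$. By (4), $\mathcal E(u[t])\le(k\Lambda)^C$ whenever $k\geq1$ and $t\ge nT-k$.

On an interval $[t_*,t_*+T+4]$ with $t_*\ge nT-k$, put $Z(t)=\int_{t_*}^t(W-W(t_*))$ and $v=u-Z$. Then

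$$\begin{gathered}\Box v+f(u)=g:=\Delta Z-2\gamma u_t-mu,\\ \|v[t]\|_{\mathcal H}+\|g(t)\|_2+\|Z\|_{C^1_{t,x}}\le(k\Lambda)^C.\end{gathered} \tag{9}$$

**Case (c).** For an interval $I\subset I_n$, the Strichartz estimate gives

$$\|u\|_{L^5(I;L^{10})}\le\Lambda^C+C|I|^{1-p/5}\|u\|^p_{L^5(I;L^{10})}.$$

A continuity argument on intervals of length $\Lambda^{-C'}$ yields $\|u\|_{L^5(I_n;L^{10})}\le\Lambda^C$. Both assertions follow, because $\|u\mathbf 1_{|u|>M}\|_S^p\le M^{p-5}\|u\|_{L^5L^{10}}^5$.

**Assertion 2 in case (b).** Here $\Box v+v^3=g+v^3-u^3$, and the right side is bounded by $\Lambda^C$ in $L^\infty L^2$. Lift $v$ periodically and apply Lemma 3 with $\chi=1$ on $I_n\times[0,2\pi]^4$. This gives $\|v\|_{L^5(I_n\times\mathbb T^4)}\le\Lambda^C$. On subintervals of $I_n$, inequality (8) holds for $v$ with $\Lambda^C$ in place of $E_1$. The subdivision argument following (8) proves the assertion.

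**Assertion 1 in cases (a) and (b).** We lift all functions to $\mathbb R^d$. Step 3 uses the classical dilation identity (see [17, 1]). The use of flux in Step 2 and the pigeonholing in Step 3 adapt ideas of Tao [19].

*Step 1: flux.* Fix $t_0\ge nT-2$ and a centre $x_0$, translated to $0$. Use the reversed time $s=t_0-t$, write $v_r$ for the radial derivative, and put $e=\frac12v_s^2+\frac12|\nabla v|^2+F(u)$. By (9),

$$\partial_se-\operatorname{div}(v_s\nabla v)=gv_s+f(u)Z_s.$$

Let $k\geq 1$ and $a\in\mathbb R$. Let $I\subset[0,k]$ be an interval of length at most one on which $0\le s+a\le2k$. Integrate the identity over $\{s\in I,\ |x|\le s+a\}$. Each section meets $O(k^d)$ periodic cells, so

$$\int_I\int_{|x|=s+a}\big(\tfrac12(v_s+v_r)^2+F(u)\big)\,dS\,ds\le(k\Lambda)^C. \tag{10}$$

*Step 2: the distant past is subcritical.* Let $\mathcal K(s)=e^{-\gamma s}|\nabla|^{-1}\sin(s|\nabla|)$, the propagator of $(\partial_t+\gamma)^2-\Delta$. For $t\ge t_1\ge nT-2$, split $u=z+u^{\rm far}+u^{\rm near}$, where

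$$\begin{gathered}z=\int_{-\infty}^t\mathcal K(t-t')\big[(\gamma^2-m)u\,dt'+dW\big],\\ u^{\rm far}=-\int_{-\infty}^{t_1}\mathcal K(t-t')f(u)\,dt',\qquad u^{\rm near}=-\int_{t_1}^t\mathcal K(t-t')f(u)\,dt'.\end{gathered}$$

Integrating the noise term by parts on each block and using the factor $e^{-\gamma s}$ gives $\|z[t]\|_{H^2\times H^1}\le\Lambda^C$. After time $t_1$, $u^{\rm far}$ solves the homogeneous equation with data $(u-z)[t_1]$. So on $[t_1,t_1+1]$,

$$\|z\|_{L^\infty H^2}+\|u^{\rm far}\|_{S'}+\sup_t\big(\|u^{\rm far}[t]\|_{\mathcal H}+\|u^{\rm near}[t]\|_{\mathcal H}\big)\le\Lambda^C. \tag{11}$$

Note that $H^2$ embeds in every $L^r$ with $r<\infty$. We claim that, for $0<R=t-t_1\le1$,

$$\|u^{\rm far}(t)\|_{p+2}\le\Lambda^CR^{-\nu},\qquad \nu=\frac d{p+1}-\frac d{p+2}. \tag{12}$$

Let $\psi_\varrho$ be a standard mollifier supported in $|x|\le\varrho$, where $\varrho\le R$. Rescale the classical decay estimate for waves with $C_c^\infty$ data [18, Chapter I]. For $s\ge\varrho$ and $d=3,4$, it gives

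$$|\mathcal K(s)\psi_\varrho(x)|\le Ce^{-\gamma s}(\varrho s)^{-(d-1)/2}\Big(1+\frac{||x|-s|}{\varrho}\Big)^{-3/2}\mathbf 1_{|x|\le2s}.$$

To estimate $\psi_\varrho*u^{\rm far}(t)$, integrate first over each cone $|x|=s+a$, and then over $a$. The $a$-integral of the weight is $O(\varrho)$.

For $s\in[s_0,2s_0]$ with $R\le s_0\le1$, the relevant part of each cone has area $O(s_0^d)$. By (10) and Hölder's inequality, the integral of $|f(u)|$ over it is at most $\Lambda^Cs_0^{(d-2)/2}$. This range therefore contributes at most $\Lambda^C\varrho^{(3-d)/2}s_0^{-1/2}$. The range $s\in[k,k+1]$, $k\ge1$, contributes at most $e^{-\gamma k}(k\Lambda)^C\varrho^{(3-d)/2}$. Summing,

$$\|\psi_\varrho*u^{\rm far}(t)\|_\infty\le\Lambda^C\varrho^{(3-d)/2}R^{-1/2}.$$

If $d=3$, let $\varrho\to0$ and interpolate with $L^6$. This gives (12), with $\nu=1/14$.

If $d=4$, interpolate with $\|(\psi_\varrho-\psi_{\varrho/2})*u^{\rm far}\|_2\le\varrho\Lambda^C$ to get

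$$\|(\psi_\varrho-\psi_{\varrho/2})*u^{\rm far}\|_5\le\Lambda^C\varrho^{1/10}R^{-3/10}.$$

Interpolation with $L^4$ gives $\|\psi_R*u^{\rm far}\|_5\le\Lambda^CR^{-1/5}$. Summing over $\varrho=2^{-i}R$ proves (12), with $\nu=1/5$.

*Step 3: a range of scales with small potential energy.* Use the coordinates of Step 1, with $t_0\ge nT$ and $0<s\le1$. Put $\alpha=(d-1)/2$, $\Gamma=s\partial_s+x\cdot\nabla+\alpha$, and

$$Q(s)=\int_{B_s}(se+v_s\,x\cdot\nabla v+\alpha vv_s)+\frac\alpha2\int_{\partial B_s}v^2,\qquad \Phi(s)=\int_{\partial B_s}\Big(v_s+v_r+\frac{\alpha v}s\Big)^2.$$

Multiplying (9) by $\Gamma v$ and integrating gives

$$Q'(s)=s\Phi(s)-\frac2{d-2}\int_{B_s}F(u)+\int_{B_s}\big(g\,\Gamma v+f(u)\,\Gamma Z\big).$$

The last integral is at most $\Lambda^Cs^{1/2}$ in absolute value. Indeed, $\|\Gamma v\|_{L^2(B_s)}\le\Lambda^Cs$ and $\|f(u)\|_{L^1(B_s)}\le\Lambda^Cs^{(d-2)/2}$.

Since $\alpha\le d-2$, radial integration by parts shows that every Lipschitz function $w$ satisfies

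$$\int_{B_s}\Big(w_r+\frac{\alpha w}{|x|}\Big)^2\le\int_{B_s}w_r^2+\frac\alpha s\int_{\partial B_s}w^2.$$

Applied to $w=v(s,\cdot)$, this gives $Q(s)\ge s\int_{B_s}F(u)$. Applied on $B_1$ to $w(x)=v(|x|,x)$, together with (10) and the trace theorem, it gives $\int_0^1\Phi\le\Lambda^C$. As $Q(0+)=0$,

$$\int_{B_s}F(u)\le\frac1s\int_0^ss'\Phi(s')\,ds'+\Lambda^Cs^{1/2}.$$

Let $0<\theta\le1/2$. For some $1\le j\le\lceil1/\theta\rceil$, the integral of $\Phi$ over $[\theta^{2j+1},\theta^{2j-1}]$ is at most $\theta\Lambda^C$. With $R_*=\theta^{2j-1}$ and $r_*=\theta^{2j}$, we obtain

$$\sup_{r_*\le s\le R_*}\int_{B_s}F(u)\le\Lambda^C\theta^{1/2},\qquad r_*\ge\theta^{2+2/\theta}. \tag{13}$$

*Step 4: smallness on small cones.* Let $K_r=\{|x-x_0|\le t_0-t\le r\}$, with $t_0\ge nT$. Suppose $0\le r'\le r\le R/2\le1/2$, and split $u$ at $t_1=t_0-R$.

By (12) and Hölder's inequality, $\|u^{\rm far}\|_{L^\infty L^{p+1}(K_r)}\le\Lambda^C(r/R)^\nu$. Also $\|z\|_{S(K_r)}\le\Lambda^Cr^{1/p}$. Using (3), (11) and the localized Strichartz estimate for $u^{\rm near}$, we get

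$$\|u\|_{S(K_r\setminus K_{r'})}\le\Lambda^{C_1}(r/R)^{\nu/p}+C_1\|u\|^p_{S(K_R\setminus K_{r'})}. \tag{14}$$

Put $\eta=\|u\|_{L^\infty L^{p+1}(K_{R_*}\setminus K_{r_*})}$. By (13), $\eta\le\Lambda^C\theta^{1/(2p+2)}$. For $r_*\le r\le R_*$, splitting at $t_0-R_*$ gives

$$\|u\|_{S'(K_{R_*}\setminus K_r)}\le\Lambda^C+C\eta\|u\|^{p-1}_{S'(K_{R_*}\setminus K_r)}.$$

Take $\theta=\Lambda^{-C_2}$ with $C_2$ large. By continuity in $r$, this $S'$ norm stays below $2\Lambda^C$. Then (3) gives $\|u\|^p_{S(K_{R_*}\setminus K_{r_*})}\le\eta\Lambda^C$.

Fix a small constant $\varepsilon_1\in(0,1/2)$ with $C_1\varepsilon_1\le1/2$. Apply (14) with $(r,R)=(r_*,R_*)$ and let $r'$ decrease from $r_*$ to $0$. If $C_2$ is large, continuity gives $\|u\|_{S(K_{r_*})}\le\varepsilon_1$.

By the lower bound on $r_*$ in (13), there is $r_1=\exp(-\Lambda^C)$ such that, for every vertex with $t_0\geq nT$,

$$\|u\|_{S(K_{r_1})}\le\varepsilon_1,\qquad \Lambda^{C_1}r_1^{\nu/p}\le\varepsilon_1^2/2.$$

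Set $r_{k+1}=r_k^2$ and $\varepsilon_{k+1}=\varepsilon_k^2$. Then $\Lambda^{C_1}r_k^{\nu/p}\le\varepsilon_k^2/2$ and $C_1\varepsilon_k^p\le\varepsilon_k^2/2$. So (14) and induction give

$$\|u\|_{S(K_{r_k})}\le\varepsilon_k\qquad(k\ge1). \tag{15}$$

*Step 5: conclusion.* Cover $I_n\times\mathbb T^d$ by $O(r_1^{-d-1})$ cones $K_{r_1}$. This bounds $\|u\|_{S(I_n)}$ by $\exp(\Lambda^C)$. The Strichartz estimate then gives

$$\|u\|_{S'(I_n)}\le\exp(\Lambda^C). \tag{16}$$

Fix $t\in I_n$, let $R=r_k/2$, and split $u$ at $t_1=t-R$. On a ball $B(x_0,R)$, the function $u^{\rm near}(t)$ depends only on $f(u)$ in the cone $K_{2R}$ with vertex $(t+R,x_0)$. By (15), the energy estimate and Sobolev's inequality, its $L^{p+1}$ norm on this ball is at most $C\varepsilon_k$.

Since $u^{\rm near}(t_1)=0$, (11) gives $\|\nabla u^{\rm near}(t)\|_2+R^{-1}\|u^{\rm near}(t)\|_2\le\Lambda^C$. Cover the torus by balls $B_i$ of radius $R$ with bounded overlap, and use Sobolev's inequality on each:

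$$\|u^{\rm near}(t)\|_{p+1}^{p+1}\le C\varepsilon_k^{p-1}\sum_i\|u^{\rm near}(t)\|^2_{L^{p+1}(B_i)}\le\Lambda^C\varepsilon_k^{p-1}.$$

The set $\{|u(t)|>M\}$ has measure at most $\Lambda^CM^{-2}$. On this set we estimate $z+u^{\rm far}$ by (11), (12) and Hölder's inequality. Altogether,

$$\|u(t)\mathbf 1_{|u|>M}\|_{p+1}\le\Lambda^C\big(\varepsilon_k^{1/2}+r_k^{-\nu}M^{-2\nu/d}\big).$$

By (3) and (16),

$$\|u\mathbf 1_{|u|>M}\|_{S(I_n)}^p\le\exp(\Lambda^C)\big(\varepsilon_k^{1/2}+r_k^{-\nu}M^{-2\nu/d}\big).$$

Since $\varepsilon_k=\varepsilon_1^{2^{k-1}}$, the first term is at most $\varepsilon^p/2$ for some $k$ with $2^k\le\Lambda^{C(\varepsilon)}$. For this $k$ we have $r_k\ge\exp(-\Lambda^{C'(\varepsilon)})$. The second term is then at most $\varepsilon^p/2$ for $M=\exp(\Lambda^q)$ with $q$ large. $\blacksquare$

## 5. Synchronization by a finite-rank coupling

Let $\pi_N$ be the orthogonal projection onto the span of $e_1,\dots,e_N$. Consider

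$$Lw+(1-\pi_N)\big(f(u+w)-f(u)\big)=0. \tag{17}$$

Then $u+w$ solves (1) with the additional finite-rank force

$$U=\pi_N\big(f(u+w)-f(u)\big).$$

Since $1-\pi_N$ is a contraction on $L^2$, the usual Strichartz iteration solves (17) locally. The solution continues as long as its $X$ norm is finite. Write $w_n=\|w[nT]\|_{\mathcal H}$.

**Proposition 5.** *There are $q\ge1$ and $\varepsilon_0,C>0$ with the following properties.*

1. *Suppose $w_n\le\varepsilon_0$ and $\lambda_{N+1}\ge\exp(\Lambda_n^q)$; in case (c), $\lambda_{N+1}\ge\Lambda_n^q$ suffices. Then $w$ exists on $I_n$, $\|w\|_{X(I_n)}\le Cw_n$, and $w_{n+1}\le e^{-3}w_n$.*
2. *In cases (b) and (c), let $N$ be arbitrary and suppose $\exp(\Lambda_n^q)w_n\le\varepsilon_0$. Then $w$ exists on $I_n$ and $\|w\|_{X(I_n)}\le\exp(\Lambda_n^q)w_n$.*

**Proof.** Let $\varepsilon\in(0,1)$ be small, and take $M=M_n$ from Proposition 4. Write $f(u+w)-f(u)=Vw$, where

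$$V=\int_0^1f'(u+\theta w)\,d\theta,\qquad V_0=\int_0^1\min\{f'(u+\theta w),f'(2M)\}\,d\theta.$$

Pointwise,

$$0\le V-V_0\le C\big(|u|^{p-1}\mathbf 1_{|u|>M}+|w|^{p-1}\big),$$

$$|V_0|\le CM^{p-1},\qquad |\nabla V_0|\le CM^{p-2}(|\nabla u|+|\nabla w|).$$

Suppose $\|w\|_X\le\varepsilon$ on an initial subinterval of $I_n$. As $H^1\subset L^4$, the function $G=V_0w$ satisfies

$$\|G\|_4+\|\nabla G\|_{4/3}\le(M\Lambda_n)^C\|w\|_{H^1}.$$

The left side controls $\|G\|_{H^{1/4}}$. Indeed, after extension by zero in the Dirichlet case,

$$\|G(\cdot+x)-G\|_2^2\le2|x|\,\|G\|_4\|\nabla G\|_{4/3}.$$

Since $\|(1-\pi_N)G\|_2\le\lambda_{N+1}^{-1/8}\|G\|_{H^{1/4}}$, we obtain

$$\|Lw\|_{L^1L^2}\le\big(C\varepsilon^{p-1}+\lambda_{N+1}^{-1/8}(M\Lambda_n)^C\big)\|w\|_X.$$

Choosing first $\varepsilon$ and then $q$ makes the bracket as small as we wish. The Strichartz estimate and continuity give $\|w\|_{X(I_n)}\le Cw_n<\varepsilon$, provided $\varepsilon_0$ is small. By the choice of $T$,

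$$w_{n+1}\le e^{-4}w_n+C\|Lw\|_{L^1L^2}\le e^{-3}w_n.$$

For assertion 2, use Proposition 4(2) to split $I_n$ into at most $\Lambda_n^C$ intervals on which $\|u\|_S\le\varepsilon$. On each,

$$\|Lw\|_{L^1L^2}\le C(\varepsilon^{p-1}+\|w\|_S^{p-1})\|w\|_S.$$

While $w$ is small, it therefore grows by at most a fixed factor on each interval. Iterate, and increase $q$ if necessary. $\blacksquare$

## 6. Proof of Theorem 1

### 6.1. Synchronization for typical noise

Put $|U|_b^2=\sum_{b_j\ne0}b_j^{-2}(U,e_j)^2$. If $\|w\|_{H^1}\le1$, estimating $f(u+w)-f(u)$ in $H^{-1}$ gives, on $I_n$,

$$|U|_b\le\Lambda_n^C\max_{j\le N}\frac{\lambda_j^{1/2}}{|b_j|}\,\|w\|_{H^1}. \tag{18}$$

For large $K$ we construct deterministic ranks $N_n$ and events $\mathcal G_n$, determined by $\zeta_0,\dots,\zeta_n$, with two properties. First,

$$\mathbb P(\mathcal G_n^c)\le C\exp\big(-c(K(n+1))^\kappa\big), \tag{19}$$

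with $C,c,\kappa$ independent of $K$. Second, let $\|w[0]\|_{\mathcal H}\le\delta$ with $\delta$ small, and solve (17) with rank $N_k$ on $I_k$. Then on $\mathcal G_0\cap\dots\cap\mathcal G_n$,

$$\|w\|_{X(I_n)}+\Big(\int_{I_n}|U|_b^2\Big)^{1/2}<C_K\delta e^{-n}. \tag{20}$$

The constant $C_K$ may depend on $K$ and on the coefficients $b_j$.

**Cases (b) and (c) under (F$_N$).** Take $N_n=N$, where $\lambda_{N+1}\ge\exp(K^q)$, and set

$$\mathcal G_n=\Big\{\sum_{k\le n}\Lambda_k^{q+3}\le K(n+1)\Big\}.$$

Use Proposition 5(1) when $\Lambda_k\le K$, and Proposition 5(2) otherwise. In both cases the growth factor over $I_k$ is at most $\exp(K^{-1}\Lambda_k^{q+3}-3)$. Induction verifies the smallness hypotheses and gives $\|w\|_{X(I_n)}\le C\delta e^{-2n}$. Since $\Lambda_n\le K(n+1)$ on $\mathcal G_n$, (18) gives (20).

For (19), note that $\sum_{k\le n}\Lambda_k^{q+3}\le C\sum_{k\le n}(1+\xi_k^{q+3})$. Truncate these i.i.d. summands at $x=(K(n+1))^{1/3}$. The probability that any is changed is at most $C(n+1)\exp(-cx^{2/(q+3)})$. For large $K$, Hoeffding's inequality bounds the probability that the truncated sum exceeds $K(n+1)/C$ by $e^{-cx}$. This proves (19), with $\kappa=2/(3q+9)$ and constants depending only on $\mathcal O,\gamma,m,p,B$.

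**Cases (a) and (c) under (ND).** Put $\kappa=1/(q\ell)$ in case (a) and $\kappa=1$ in case (c). Set

$$\mathcal G_n=\{\Lambda_n\le K(n+1)^{\kappa/2}\}.$$

A union bound gives $\mathbb P(\Lambda_n>x)\le Ce^{-cx^2}$, and (19) follows.

Let $N_n$ be the least rank allowed by Proposition 5(1) when $\Lambda_n$ is replaced by $K(n+1)^{\kappa/2}$. By Weyl's law, $\log^\ell(2+N_n)\le C_K\sqrt{n+1}$. By (ND), the factor multiplying $\|w\|_{H^1}$ in (18) is at most $\exp(C_K\sqrt{n+1})$. Proposition 5(1) gives $\|w\|_{X(I_n)}\le C\delta e^{-3n}$, and (20) follows.

In each case, fix $K$ so that the right sides of (19) sum to at most $1/16$. In the finite-rank case this fixes $N$, with the dependence stated in the theorem. Then fix $\delta$ so that $\sum_nC_K\delta e^{-n}\le1/16$. Let $\mathcal B$ be the closed ball of radius $\delta$ about $0$ in $\mathcal H$. From now on constants may depend on all the data.

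### 6.2. Return to $\mathcal B$

Drive two solutions with the same noise, and let $E_n$ be the sum of their energies at time $nT$. Let $n_0$ be the first $n$ at which both lie in $\mathcal B$. We claim that

$$\mathbb E\,e^{cn_0}\le C(1+E_0). \tag{21}$$

By (4), $\mathbb EE_l\le2^{-l}E_0+D$ for a constant $D>0$. Choose $l\geq1$ with $2^{-l}8D\le\delta^2/4$. If $E_0\le8D$ and $\xi_0,\dots,\xi_{l-1}$ are small enough, then $E_l\le\delta^2/2$, so $n_0\le l$. This has probability at least some $p_0>0$.

Put $\mathcal V_n=1+p_0E_n/(2D)$. Treating $E_0\le8D$ and $E_0>8D$ separately gives $\mathbb E[\mathcal V_l;\,n_0>l]\le\vartheta\mathcal V_0$ for a fixed $\vartheta<1$. Iteration proves (21).

### 6.3. Hiding the coupling in the noise

We use the following consequence of Girsanov's theorem and Pinsker's inequality [6, Appendix]. If $U$ is adapted, takes values in the span of the forced modes, and satisfies $\int|U|_b^2\le\epsilon^2$ almost surely, then the laws of $W$ and $W+\int U$ are within $\epsilon$ in total variation.

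Fix $\mathbf y\in\mathcal B$. We construct, block by block, the reference solution $u$ with noise increments $\zeta_n$, and a solution $u'$ starting at $\mathbf y$ with increments $\zeta_n'$. Set $w[0]=\mathbf y$.

Suppose no failure has occurred before block $n$. Draw $\zeta_n$ independently of the past and solve (17) with rank $N_n$. Set $U$ to zero from the first time $t$ at which the left side of (20), computed on $[nT,t]$, reaches $C_K\delta e^{-n}$. By a measurable maximal coupling [11, Section 1.2], draw $\zeta_n'$ so that, conditionally on the past, it has the law of $\zeta_n$ and

$$\mathbb P\Big(\zeta_n'\ne\zeta_n+\int_{nT}^{\cdot}U\Big)\le C_K\delta e^{-n}.$$

If these paths differ, or if $\mathcal G_n$ fails, declare failure at $n_1=n+1$. After failure, use identical fresh increments for the two solutions. Let $n_2\ge n_1$ be the first index at which both lie in $\mathcal B$. If failure never occurs, set $n_1=n_2=\infty$.

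Both sequences of increments have the correct conditional laws in the joint block filtration. By (19) and the choice of $K$ and $\delta$,

$$\mathbb P(n_1<\infty)\le\tfrac18,\qquad \mathbb P(n_1=n)\le Ce^{-cn^\kappa}.$$

On $\{n_1=\infty\}$, (20) shows that $U$ is never stopped. By pathwise uniqueness $u'=u+w$, so $\|u'[t]-u[t]\|_{\mathcal H}\le Ce^{-t/T}$.

By (4), the energies of $u$ and $u'$ have uniformly bounded second moments. Hence (21) and Cauchy–Schwarz give, for small $c_1>0$,

$$\mathbb E[e^{c_1n_2^\kappa};\,n_1<\infty]\le C\sum_ne^{c_1n^\kappa}\,\mathbb P(n_1=n)^{1/2}\le C.$$

Put $\Omega(t)=\exp(c_2(t/T)^\kappa)$. By Hölder's inequality and $\mathbb P(n_1<\infty)\le1/8$, we can choose $c_2>0$ so small that

$$\mathbb E[\Omega(n_2T);\,n_1<\infty]\le\tfrac14\qquad\text{for all }\mathbf y\in\mathcal B. \tag{22}$$

### 6.4. Conclusion

Fix a 1-Lipschitz $\varphi:\mathcal H\to[-1,1]$ and let

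$$\mathcal D(t)=\sup_{\mathbf y\in\mathcal B}|P_t\varphi(\mathbf y)-P_t\varphi(0)|.$$

For $\mathbf y\in\mathcal B$, the strong Markov property at time $n_2T$ gives

$$|P_t\varphi(\mathbf y)-P_t\varphi(0)|\le Ce^{-t/T}+2\,\mathbb P(t<n_2T<\infty)+2\,\mathbb E[\mathcal D(t-n_2T);\,n_2T\le t].$$

Since $\kappa\le1$, we have $\Omega(t+t')\le\Omega(t)\Omega(t')$. By (22), the finite number $D_*=\sup_{t\le t_*}\Omega(t)\mathcal D(t)$ satisfies $D_*\le C+\frac12D_*$, for every $t_*$. Thus $\mathcal D(t)\le C/\Omega(t)$.

For arbitrary $\mathbf y\in\mathcal H$, run the solutions from $\mathbf y$ and from $0$ with the same noise until time $n_0T$. By (21),

$$|P_t\varphi(\mathbf y)-P_t\varphi(0)|\le\frac{C\,\mathbb E\,\Omega(n_0T)}{\Omega(t)}\le\frac{C(1+\mathcal E(\mathbf y))}{\Omega(t)}. \tag{23}$$

Average (23) over $\mathbf y=u[t']$. Since $\sup_{t'}\mathbb E\,\mathcal E(u[t'])<\infty$,

$$|P_{t+t'}\varphi(0)-P_t\varphi(0)|\le C/\Omega(t)\qquad(t'\ge0).$$

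So the laws of $u[t]$ are Cauchy in the bounded-Lipschitz metric, which is complete. Their limit $\mu$ is stationary by the Feller property. Letting $t'\to\infty$ and using (23) proves (2).

Finally, let $\mu'$ be any stationary probability measure. By (2) and dominated convergence,

$$\int\varphi\,d\mu'=\int P_t\varphi\,d\mu'\longrightarrow\int\varphi\,d\mu.$$

Hence $\mu'=\mu$. $\blacksquare$
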